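\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\FO}{\mathsf{FO}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\WR}{\mathrm{WReach}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\own}{\mathrm{own}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\defproblem}[3]{\medskip\noindent\fbox{\begin{minipage}{0.95\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Task:} #3\end{minipage}}\medskip}

\title{Dynamic first-order model checking\\ for strings with arcs and for sparse graphs}
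\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every first-order property of a string can be maintained under substitutions in time $\Oh(\log\log n)$. Olkowski et al.\ [STACS'23] used this meta-theorem to dynamize parameterized string problems. We prove dynamic meta-theorems for first-order logic on much richer structures. Among classes closed under subgraphs, they reach the limit of static tractability, both with and without a linear order.

We first consider strings whose positions may be joined by arcs, that is, ordered graphs. As long as the arcs avoid a fixed grid pattern, every first-order property can be maintained in polylogarithmic amortized time under changes of letters, arcs and positions. As an application, for every fixed permutation $\pi$ we maintain in polylogarithmic amortized time whether an arbitrary dynamic sequence of numbers contains the pattern $\pi$.

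Next, we prove a dynamic version of the theorem of Grohe, Kreutzer and Siebertz. On every nowhere dense class of graphs, every first-order property can be maintained under edge insertions and deletions in amortized time $\Oh(n^\eps)$, for any $\eps>0$. On classes of bounded expansion the time is $2^{\Oh(\sqrt{\log n})}$. All our data structures are deterministic.
\end{abstract}

\section{Introduction}

A parameterized dynamic data structure maintains the answer to a problem while the instance changes. Its update time may depend arbitrarily on the parameter, but should grow very slowly with the size of the instance~\cite{AMW,Chen}. The most useful results in this area are \emph{meta-theorems}, which handle all problems definable in some logic at once.

For strings, such a meta-theorem was formulated by Olkowski, Pilipczuk, Rychlicki, W\k{e}grzycki and Zych-Pawlewicz~\cite{OPRWZ}, who derived it from the work of Frandsen et al.~\cite{FMS}. It says that every sentence of first-order logic $\FO$ can be maintained under substitutions in time $\Oh(\log\log n)$. They applied it to \textsc{Disjoint Factors} and \textsc{Edit Distance}. Its proof uses semigroups, and it relies on the fact that the order is the only relation between positions. In this work we ask what happens when there are other relations, and these change too.

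\defproblem{\textsc{Dynamic $\FO$ Model Checking}}{A sentence $\phi$ and a colored graph $G$, possibly with a linear order on its vertices}{Maintain whether $G\models\phi$ while edges are inserted and deleted and vertices are recolored.}

Some promise about $G$ is necessary, because the static problem is already intractable. The static boundary is known for classes closed under subgraphs: it is bounded twin-width for ordered graphs~\cite{TwI,TwIV}, and nowhere denseness for unordered graphs~\cite{DKT,GKS}. Much less has been known in the dynamic setting. All of $\FO$ can be maintained on graphs of bounded or low degree~\cite{BKS,Vigny}, and even monadic second-order logic can be maintained on graphs of bounded treewidth~\cite{KMNPS,Kor}. On classes of bounded expansion and on nowhere dense classes, Dvo\v{r}\'ak and T\r{u}ma~\cite{DT} maintain counts of induced subgraphs, which covers existential sentences. We are not aware of an earlier $n^{o(1)}$ bound for all of $\FO$, even on planar graphs. We show that on both sides the dynamic boundary is the same as the static one.

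\medskip

We begin with strings. A colored ordered graph is a string with \emph{arcs} between some of its positions. A \emph{$t$-grid} in it consists of intervals $I_1<\dots<I_t<J_1<\dots<J_t$ such that every $I_a$ is joined by an arc to every $J_b$. A subgraph-closed class of ordered graphs has bounded twin-width exactly when it avoids some grid~\cite{TwI,TwIV}. Examples are nested words, and more generally strings whose arcs split into fewer than $t$ non-crossing families. Two such families already give unbounded treewidth. For ordered graphs we also allow inserting and deleting isolated vertices.

\begin{theorem}\label{thm:ordered}
Let $t\in\mathbb N$ and let $\phi$ be an $\FO$ sentence of quantifier rank $q$. There is a deterministic data structure that maintains whether $G\models\phi$ for a dynamic colored ordered graph $G$ with at most $n$ vertices, provided that $G$ never contains a $t$-grid. Its amortized update time is $\Oh_{t,\phi}\big((\log n)^{2^{\Oh(q)}}\big)$, and its initialization time is $n$ times this bound.
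\end{theorem}

The $\Oh(\log\log n)$ bound for plain strings cannot extend to this setting. Already for non-crossing arcs, time $\Omega(\log n/\log\log n)$ is necessary (Proposition~\ref{prop:lb}).

Theorem~\ref{thm:ordered} also applies to problems that come with no promise. Our example is the following string problem, which Guillemot and Marx~\cite{GM} proved to be fixed-parameter tractable.

\defproblem{\textsc{Permutation Pattern}}{A permutation $\pi$ of $[k]$ and a sequence of integers $a_1,\dots,a_n$}{Decide whether there are indices $i_1<\dots<i_k$ such that $a_{i_x}<a_{i_y}$ whenever $\pi(x)<\pi(y)$.}

\begin{theorem}\label{thm:perm}
The answer to \textsc{Permutation Pattern} can be maintained deterministically, under arbitrary changes of single entries $a_i$, in amortized time $\Oh_k\big((\log n)^{2^{\Oh(k)}}\big)$. The initialization time is $n$ times this bound.
\end{theorem}

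Next, we drop the order. A class of graphs is \emph{nowhere dense} if for every $r$ there is a clique such that no subdivision of it, with at most $r$ new vertices per edge, is a subgraph of a member of the class. It has \emph{bounded expansion} if for every $r$ the graphs having such a subdivision in a member of the class have bounded average degree. Planar graphs, graphs of bounded degree, and graphs excluding a fixed topological minor all have bounded expansion.

\begin{theorem}\label{thm:sparse}
Let $\Cc$ be a nowhere dense class, let $\phi$ be an $\FO$ sentence, and let $\eps>0$. There is a deterministic data structure that maintains whether $G\models\phi$ for a dynamic colored $n$-vertex graph $G$ that always belongs to $\Cc$. Its amortized update time is $\Oh_{\Cc,\phi,\eps}(n^\eps)$, and its initialization time is $n$ times this bound. If $\Cc$ has bounded expansion, the amortized update time is $2^{\Oh_{\Cc,\phi}(\sqrt{\log n})}$.
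\end{theorem}

Both meta-theorems also let us test a formula with free variables on a given tuple, by coloring the tuple temporarily. We do not obtain worst-case bounds, and we leave open whether polylogarithmic time is possible on classes of bounded expansion.

Both proofs let each quantifier range over a few \emph{representatives} instead of all vertices. This idea is known from static algorithms~\cite{TwI,GGK}, and the difficulty is to keep the representatives up to date.

For Theorem~\ref{thm:ordered} we use a hierarchy of partitions into intervals. Its static construction follows~\cite{GM,TwII}, and local types along such a hierarchy were studied in~\cite{GPPT}. The new step is to maintain the hierarchy. Splitting an interval may force its neighbors to split, and we use the Marcus--Tardos theorem to show that these cascades lose only a factor $1+\Oh(1/\log n)$ per level.

For Theorem~\ref{thm:sparse} we compress the graph to a small subgraph containing the recently updated vertices, and we recurse on this subgraph. This rebuilding scheme is familiar from dynamic vertex sparsifiers~\cite{CGHPS,KNPS}. The new step is an online compression for $\FO$ that changes neither the graph class nor the formula, so it can be iterated. Its analysis builds on the study of types in sparse graphs by Pilipczuk, Siebertz and Toru\'nczyk~\cite{PST}.

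\subparagraph*{Organization}
Section~\ref{sec:prelim} fixes the notation. Theorems~\ref{thm:ordered} and~\ref{thm:perm} are proved in Section~\ref{sec:ordered}, and Theorem~\ref{thm:sparse} in Section~\ref{sec:sparse}. Section~\ref{sec:lb} discusses lower bounds. Appendix~\ref{sec:app} proves a locality lemma.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. A \emph{colored graph} is a simple graph with finitely many distinguished vertex subsets, called colors. Formulas may use equality, adjacency, the colors, and the order if there is one. Constants hidden in $\Oh(\cdot)$ may depend on the sentence and on the class of graphs.

We write $(G,\bar a)\equiv^q(G',\bar a')$ if Duplicator wins the $q$-round Ehrenfeucht--Fra\"iss\'e game that starts with $\bar a$ and $\bar a'$ pebbled. This holds if and only if the two tuples satisfy the same formulas of quantifier rank at most $q$. For a fixed number of colors and a fixed tuple length there are boundedly many classes of $\equiv^q$, and each is defined by a formula of rank $q$; see~\cite{Libkin}.

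For a vertex set $T$, we write \emph{$y\equiv^q_T y'$ in $G$} if Duplicator wins on $(G,y)$ and $(G,y')$ when, in addition, every vertex of $T$ is pebbled on both sides from the start. We omit $T$ when it is empty, and we use the same notation for tuples.

The following lemma says that Duplicator may ignore distant vertices.

\begin{lemma}[Layers]\label{lem:layers}
Let $G$ be a colored graph, possibly ordered. Let $\ell\colon V(G)\to\mathbb N\cup\{\infty\}$, and let $\chi$ be a labelling of the vertices. Suppose that whenever $\ell(x)\le 2^q$ and $\ell(z)\ge\ell(x)+2$, the vertices $x$ and $z$ are non-adjacent and their relative order is determined by $\chi(x)$ and $z$. Let $Z=\{z:\ell(z)>2^q\}$, and let $G'$ be $G-Z$ with the values of $\ell$ and $\chi$ added as colors. If $\ell(y)=\ell(y')=0$ and $y\equiv^q y'$ in $G'$, then $y\equiv^q_Z y'$ in $G$.
\end{lemma}
\begin{proof}
With $j$ rounds left, Duplicator keeps a number $a$ with $a+2^j\le 2^q$ such that each pebbled pair is of one of two kinds. An \emph{inner} pair has $\ell\le a$ and was played according to her strategy in $G'$. An \emph{outer} pair is the same vertex on both sides, and has $\ell>a+2^j$. Initially $a=0$, the pair $(y,y')$ is inner, and the vertices of $Z$ are outer.

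Suppose Spoiler picks $z$. If $\ell(z)\le a+2^{j-1}$, she answers by her strategy in $G'$ and increases $a$ by $2^{j-1}$. Otherwise she answers $z$. The invariant is preserved in both cases. At the end, outer vertices have $\ell\ge a+2$. The two vertices of an inner pair have the same label, so they relate to every outer vertex in the same way.
\end{proof}

\subparagraph*{Computation model}
We use the word RAM. Vertices of ordered graphs are positive integers that fit in a word, ordered naturally. Dictionaries are balanced search trees. The answer is recomputed after each update, so a query takes constant time. Amortized time $\tau$ means that the initialization and any $m$ updates take total time $\Oh((n+m)\tau)$.

\section{Strings with arcs}\label{sec:ordered}

In this section we prove Theorems~\ref{thm:ordered} and~\ref{thm:perm}. We use one external result.

\begin{lemma}[Marcus and Tardos~\cite{MT}]\label{lem:mt}
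For every $t$ there is an integer $c\ge1$ such that every ordered graph with $\nu$ vertices and no $t$-grid has at most $c\nu$ arcs.
\end{lemma}

The usual statement is that a $\nu\times\nu$ zero-one matrix with more than $c\nu$ ones has row intervals $I_1<\dots<I_{2t}$ and column intervals $J_1<\dots<J_{2t}$ with a one in every zone. We have $I_t<J_{t+1}$ or $J_t<I_{t+1}$, so for an adjacency matrix this gives a $t$-grid.

\subsection{Hierarchies of intervals}

We first make the arcs a matching. Replace each vertex $v$ by a \emph{marker} $(v,0)$, which keeps the colors of $v$ and gets one new color. Replace each arc $uv$ by an arc between new vertices $(u,v)$ and $(v,u)$. Order the pairs lexicographically, and call the pairs with first coordinate $v$ the \emph{block} of $v$.

A vertex belongs to the block of the last marker preceding it. Hence $\phi$ translates to a sentence about the matching whose rank is larger by a constant. Each update translates to $\Oh(1)$ updates.

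\begin{lemma}
If the matching contains a $3t$-grid, then the original graph contains a $t$-grid.
\end{lemma}
\begin{proof}
Let $I_1<\dots<I_{3t}<J_1<\dots<J_{3t}$ be the grid. Suppose $I_a<I_{a'}$ both lie in the block of $v$. Take an arc from $(v,u)\in I_a$ to $(u,v)\in J_2$ and an arc from $(v,u')\in I_{a'}$ to $(u',v)\in J_1$. Comparing the first endpoints gives $u<u'$, and comparing the second gives $u'<u$, a contradiction. Symmetrically, no block contains two of the $J_b$. Therefore no block meets two of the intervals $I_1,I_4,\dots,I_{3t-2},J_3,J_6,\dots,J_{3t}$. Their projections to the first coordinate form a $t$-grid.
\end{proof}

Instead of deleting a vertex, we leave it isolated and uncolored. We restart from scratch after every $n$ updates, and we add a dummy smallest vertex. After renaming $t$, $\phi$ and $q$, we may thus assume the following. The graph $G$ is an ordered matching with no $t$-grid and at most $N=\Oh(n)$ vertices. An update adds or removes an arc, recolors a vertex, or adds an isolated vertex that is not the smallest. Let $c$ be the constant of Lemma~\ref{lem:mt}.

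\begin{definition}[Hierarchy]
Let $V(G)=B_0\supseteq B_1\supseteq\dots\supseteq B_L$, where $B_L$ contains only the smallest vertex. Cutting $V(G)$ just before each element of $B_i$ gives intervals, called the \emph{parts of level $i$}. The sequence is a \emph{hierarchy} if every part of level $i\ge1$ is the union of at most two parts of level $i-1$, its \emph{children}.

The graph $Q_i$ has the parts of level $i$ as vertices, and two distinct parts are adjacent if an arc joins them. The \emph{degree} of the hierarchy is the largest degree in any $Q_i$.
\end{definition}

Parts of different levels are regarded as different, even if they are equal as sets. Note that $Q_i$ has no $t$-grid. We say that an update \emph{changes} a part if the part is created by the update or contains a vertex involved in it.

\begin{lemma}[Hierarchy data structure]\label{lem:hierarchy}
Every ordered matching with no $t$-grid and at most $N$ vertices has a hierarchy with $\Oh(\log N)$ levels and degree at most $16c$.

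Moreover, one can maintain a hierarchy of $G$ with $L=\Oh(\log n)$ levels and degree at most $d=\Oh(\log n)$, together with the graphs $Q_i$, and list the changed parts after each update. The amortized update time is $\log^{\Oh(1)}n$.
\end{lemma}

We prove Lemma~\ref{lem:hierarchy} in Section~\ref{sec:maintain}. First we show how it implies Theorem~\ref{thm:ordered}.

\subsection{Representatives}

Let $\rho=2^q$. For a part $P$ of level $i$, let $G_P$ be the subgraph of $G$ induced by the parts at distance at most $\rho$ from $P$ in $Q_i$, where each of these parts gets its own additional color. Let $K(P)\subseteq P$ contain exactly one vertex from each class of the relation ``$y\equiv^q y'$ in $G_P$'' on $P$. We say that $P$ is \emph{close} to a set $T$ if $G_P$ contains a vertex of $T$.

A colored ordered graph $H$ is \emph{$i$-admissible} if it arises from $G$ by restricting to a union of level-$i$ parts and adding colors that are unions of level-$i$ parts. For such $H$ and $T\subseteq V(H)$, let $\Rep_i(H,T)$ be the union of the sets $K(P)$ over all parts $P\subseteq V(H)$ that either have level $i$, or have a smaller level and a parent close to $T$.

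\begin{lemma}\label{lem:rep}
If $H$ is $i$-admissible and $T\subseteq V(H)$, then for every $y\in V(H)$ there is $y'\in\Rep_i(H,T)$ with $y\equiv^q_T y'$ in $H$.
\end{lemma}
\begin{proof}
Consider the parts of levels $0,\dots,i$ that contain $y$. If all are close to $T$, then $K(\{y\})=\{y\}$ is included in $\Rep_i(H,T)$, and we take $y'=y$.

Otherwise let $P$ be the highest one that is not close to $T$, and let $j$ be its level. Then $K(P)\subseteq\Rep_i(H,T)$. Choose $y'\in K(P)$ with $y\equiv^q y'$ in $G_P$. We apply Lemma~\ref{lem:layers} to $H$, where $\chi(x)$ is the level-$j$ part containing $x$ and $\ell(x)$ is its distance from $P$ in $Q_j$. Vertices whose layers differ by at least two lie in distinct non-adjacent intervals, so the assumption of that lemma holds.

Duplicator's strategy in $G_P$ always answers within the same level-$j$ part. Hence it remains winning after restricting to $V(H)$ and adding $\ell$, $\chi$ and the extra colors of $H$. Finally, $\ell>\rho$ on $T$, because $P$ is not close to $T$.
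\end{proof}

In a hierarchy of degree at most $d$, where $d\ge2$, a vertex is close to at most $2d^\rho$ parts per level. So if all sets $K(P)$ have size at most $\kappa$, and $H$ consists of $h$ parts of level $i$, then
\begin{equation}\label{eq:size}
|\Rep_i(H,T)|\le\kappa\,\big(h+4|T|\,L\,d^\rho\big).
\end{equation}

The graph $G_P$ may have polylogarithmically many colors, so the generic bound on $|K(P)|$ is a tower of exponentials in $\log n$. The true size is much smaller.

\begin{lemma}\label{lem:kappa}
In the maintained hierarchy, $|K(P)|=\Oh(\log^{\rho+1}n)$ for every part $P$.
\end{lemma}
\begin{proof}
Let $G'$ be $G_P$ without the additional colors. Let $W$ consist of the first vertices of the parts that form $G_P$, so $|W|\le 2d^\rho$. The part containing a vertex is determined by comparing this vertex with $W$. Hence $y\equiv^q_W y'$ in $G'$ implies $y\equiv^q y'$ in $G_P$.

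For the analysis only, take a hierarchy of $G'$ of degree at most $16c$. In this hierarchy the graphs defining the sets $K(\cdot)$ have boundedly many colors, so these sets have size $\Oh(1)$. By Lemma~\ref{lem:rep} at the top level and by~\eqref{eq:size}, the relation $\equiv^q_W$ on $G'$ has $\Oh(|W|\log n)$ classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordered} assuming Lemma~\ref{lem:hierarchy}]
We maintain the hierarchy and all sets $K(P)$. On level $0$ we have $K(P)=P$. We show how to compute $K(P)$ for a part $P$ of level $i\ge1$, given the sets on lower levels.

The graph $G_P$ is $(i-1)$-admissible and consists of at most $4d^\rho$ parts of level $i-1$. By Lemma~\ref{lem:rep} with $T=\emptyset$, the set $\Rep_{i-1}(G_P,\emptyset)\cap P$ meets every class that has to be represented. It remains to test which of these candidates are equivalent.

We do so by searching the game tree. When the pebbles on one side form a set $T$, we allow on that side only moves in $\Rep_{i-1}(G_P,T)$. By Lemma~\ref{lem:rep}, any other move can be replaced by an allowed one without changing the winner. By~\eqref{eq:size} and Lemma~\ref{lem:kappa} there are $\Oh(\log^{2\rho+2}n)$ allowed moves, and they can be listed by breadth-first searches in the graphs $Q_j$. Thus $K(P)$ is computed in time $\Oh(\log^{\Oh(q\rho)}n)$.

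The set $K(P)$ depends only on $P$ and $G_P$. If no part within distance $\rho$ of $P$ in the updated graph $Q_i$ has changed, then $G_P$ is the same as before. So each changed part forces at most $2d^\rho$ recomputations, which we perform level by level from the bottom.

Finally, we evaluate $\phi$ recursively. When the variables assigned so far form a set $T$, the next quantifier ranges over $\Rep_L(G,T)$. This is correct by Lemma~\ref{lem:rep} and takes time $\Oh(\log^{\Oh(q\rho)}n)$. Since $q\rho=2^{\Oh(q)}$, the theorem follows.
\end{proof}

\subsection{Maintaining the hierarchy}\label{sec:maintain}

We now prove Lemma~\ref{lem:hierarchy}. Put
\[
L=\lceil\log_{24/23}N\rceil\qquad\text{and}\qquad d=16c+8cL.
\]

\subparagraph*{Building a level}
To \emph{build} level $i$, group the parts of level $i-1$ into consecutive pairs, and merge each pair in which both parts have degree at most $8c$ in $Q_{i-1}$.

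Suppose level $i-1$ has $\nu\ge2$ parts. By Lemma~\ref{lem:mt}, fewer than $\nu/4$ of them have degree above $8c$. There are at least $\nu/3$ pairs, so at least $\nu/12$ pairs are merged. Therefore, right after building,
\begin{equation}\label{eq:fresh}
|B_i|\le\max\big(1,\tfrac{11}{12}|B_{i-1}|\big).
\end{equation}
A merged part has degree at most $16c$, and a part with one child has degree at most that of its child. The graph $Q_0$ has degree at most $1$. So building levels $1,\dots,L$ gives a hierarchy of degree at most $16c$. This proves the first statement of the lemma, and it is also our initialization.

\subparagraph*{Updates}
We keep the degree at most $d$, and we keep
\begin{equation}\label{eq:shrink}
|B_i|\le\max\big(1,\tfrac{23}{24}|B_{i-1}|\big)\qquad\text{for all }i\in[L].
\end{equation}
The latter implies $|B_L|=1$. A new vertex is added to all the sets $B_0,\dots,B_L$. After every update we do the following for $i=1,\dots,L$.
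\begin{enumerate}[nosep]
\item While some part of level $i$ has two children and degree above $d$, \emph{break} it: add the first vertex of its second child to all of $B_i,B_{i+1},\dots,B_L$.
\item If~\eqref{eq:shrink} fails for $i$, build levels $i,\dots,L$ anew and stop.
\end{enumerate}

A vertex added to $B_{i-1}$ is always added to $B_i$ as well. Hence $B_{i-1}\setminus B_i$ can only shrink between two builds of level $i$, and no part ever has more than two children. After Step~1, a part with two children has degree at most $d$. So does a part with one child, because level $i-1$ has already been repaired. Thus all invariants are restored.

We store each $B_i$ in a search tree and each $Q_i$ as adjacency lists. When level $i$ is processed, level $i-1$ is final. So a part of level $i$ has at most $2d$ neighbors, and its list can be recomputed from the lists of its children in time $\Oh(d\log n)$. We need to recompute the lists, and test the degrees, only for the changed parts and their neighbors. Hence the running time is $\log^{\Oh(1)}n$ per changed part, and it remains to count these parts.

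\subparagraph*{Runtime}
An \emph{epoch} of level $i$ is the period between two consecutive builds of this level, or the period after the last one. The key estimate is the following.

\begin{claim}\label{cl:epoch}
Suppose that during an epoch of level $i\ge 1$ there are $m$ updates, $M$ vertices are added to $B_i$, and $D$ parts of level $i$ are broken. Then
\[
(d-16c)\,D\le 4cM+2m.
\]
\end{claim}
\begin{proof}
View a part as the range of keys from its first vertex up to, but excluding, the next element of $B_i$. Then every addition to $B_i$ splits one range in two. Call the parts at the start of the epoch \emph{initial}, and call an initial part \emph{intact} if it is never split. At the end of the epoch, the initial parts that are not intact are divided into at most $2M$ \emph{pieces}.

Let $F$ be the graph on the pieces in which two pieces are adjacent if they are joined by an arc that was present at the start of the epoch. The graph $F$ has no $t$-grid, so it has at most $2cM$ edges.

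Consider a part $P$ at the moment it is broken. It contains an element of $B_{i-1}\setminus B_i$, and this element has been there since the start of the epoch. Hence $P$ lies in an initial part $P^0$ that was created by a merge and had degree at most $16c$. Each initial part contains at most one such element, so different breaks have different parts $P^0$.

For each of the more than $d$ neighbors of $P$, choose one arc joining it to $P$. The chosen arcs are of three kinds.
\begin{itemize}[nosep]
\item Arcs inserted during the epoch. Each is chosen for at most two breaks, so there are at most $2m$ such choices in total.
\item Other arcs that lead to intact parts. They lead to distinct initial neighbors of $P^0$, so there are at most $16c$ of them per break.
\item The remaining arcs. Each joins a piece inside $P$ to a piece outside $P$, and for one break these outside pieces are distinct. So they give distinct edges of $F$. An edge of $F$ is used by at most two breaks, one for each end, so there are at most $4cM$ such choices in total.
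\end{itemize}
Summing over all breaks gives $dD\le 2m+16cD+4cM$.
\end{proof}

Now consider a sequence of $m$ updates. Let $M_i$ be the total number of additions to $B_i$, not counting builds, and let $D_i$ be the total number of breaks on level $i$. Then $M_0\le m$ and $M_i=M_{i-1}+D_i$. Summing Claim~\ref{cl:epoch} over the epochs gives $D_i\le(M_i+m)/(2L)$. Hence
\[
M_i+m\ \le\ \Big(1-\frac1{2L}\Big)^{-1}(M_{i-1}+m),
\qquad\text{and so}\qquad
M_i+m\ \le\ \Big(1-\frac1{2L}\Big)^{-L}\cdot 2m\ \le\ 4m .
\]
Each addition creates at most two parts. So outside builds, $\Oh(Lm)$ parts change.

Finally, suppose that~\eqref{eq:shrink} fails for $i$. At the start of the current epoch of level $i$ we had~\eqref{eq:fresh}, and $B_{i-1}$ has only grown since then. Therefore at least $\max(1,|B_{i-1}|/24)$ vertices were added to $B_i$ during this epoch. Building levels $i,\dots,L$ creates $\Oh(|B_{i-1}|+L)$ parts, which is $\Oh(L)$ per addition. In total, $\Oh(L^2m)$ parts change. This proves Lemma~\ref{lem:hierarchy}, and with it Theorem~\ref{thm:ordered}.

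\subsection{Permutation Pattern}

To remove the promise we postpone the insertions that would violate it. This technique is due to Eppstein et al.~\cite{EGIS}, and it was used for parameterized problems in~\cite{Chen}.

\begin{proof}[Proof of Theorem~\ref{thm:perm}]
Form an ordered graph whose vertices are the positions $1,\dots,n$, followed by the values that occur in the sequence. Join each position $i$ to the value $a_i$. Containing $\pi$ is a property of the set of arcs that is preserved when arcs are added, and it is expressed by a sentence with $2k$ quantifiers.

If a set of these arcs contains a $k$-grid, then it contains $\pi$: choose an arc between $I_x$ and $J_{\pi(x)}$ for each $x\in[k]$. Consequently, a set of arcs that avoids $\pi$, together with any one further arc, has no $(k+1)$-grid.

We keep a set of arcs that avoids $\pi$ in the data structure of Theorem~\ref{thm:ordered}, with $t=k+1$. The other arcs wait in a queue, which initially holds all arcs. An update removes the old arc from wherever it is stored and appends the new arc to the queue.

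After the initialization and after each update, we move arcs from the queue to the data structure one by one. If $\pi$ appears, we move the last arc back and stop. The sequence contains $\pi$ if and only if the queue is then nonempty. Every arc is moved successfully at most once, and every update causes at most one failed move.
\end{proof}

\section{Sparse graphs}\label{sec:sparse}

In this section we prove Theorem~\ref{thm:sparse}. Graphs are now unordered. We may assume that $\Cc$ is closed under subgraphs, since taking this closure preserves both nowhere denseness and bounded expansion. We write the sentence in prenex form and restrict each variable to a new color:
\[
\phi=\mathsf Q_1x_1\in D_1\ \dots\ \mathsf Q_qx_q\in D_q\ \ \psi(x_1,\dots,x_q).
\]
Here $q\ge1$, and $\psi$ is quantifier-free and does not mention the colors $D_i$. In the input graph every $D_i$ contains all vertices.

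The main tool is a data structure that works on a graph that does not change.

\begin{definition}[Selector]
A \emph{selector} with parameters $(s,\tau)$ is given a colored graph $G_0\in\Cc$ with $\nu\le n$ vertices. It then receives the elements of a set $T\subseteq V(G_0)$ one by one. It maintains a growing set $R\supseteq T$ such that at all times:
\begin{itemize}[nosep]
\item $|R|\le s(|T|+1)$; and
\item for every vertex $y$ there is $y'\in R$ with $y\equiv^q_T y'$ in $G_0$.
\end{itemize}
Its total running time is $\Oh(\tau(\nu+1))$.
\end{definition}

\begin{lemma}[Selector data structure]\label{lem:selector}
For every $\delta>0$ there is a selector with $s,\tau=\Oh(n^\delta)$. If $\Cc$ has bounded expansion, there is one with $s=\Oh(1)$ and $\tau=\Oh(\log n)$. In both cases we may assume that $\tau\ge s\log n$, and that every graph in $\Cc$ with $\nu\le n$ vertices has at most $s\nu$ edges.
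\end{lemma}

\subsection{Recursive compression}

\begin{proof}[Proof of Theorem~\ref{thm:sparse} assuming Lemma~\ref{lem:selector}]
We design a data structure $\mathbb D(m)$ that starts with the empty graph and processes at most $m$ updates. Besides edge updates and recolorings, it allows adding isolated vertices. The graph must stay in $\Cc$ and have at most $n$ vertices. Let $b$ be a parameter to be fixed later.

If $m\le b$, we evaluate $\phi$ by brute force after each update, in time $\Oh(b^q\log n)$. Otherwise we divide the updates into at most $b$ \emph{phases} of $\lceil m/b\rceil$ updates each.

At the start of a phase, we take a copy $G_0$ of the current graph and start $q$ selectors on it. Let $U$ be the set of vertices added during the phase. Let $T_0$ be the set of vertices of $G_0$ involved in the updates of the phase; a vertex is put in $T_0$ just before the update is applied. For $i\in[q]$, the $i$-th selector receives $T_{i-1}$, and we call its output $T_i$. Put $S_i=T_i\cup U$.

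Let $G$ be the current graph. The \emph{kernel} $H$ is the induced subgraph $G[S_q]$, with each color $D_i$ replaced by $D_i\cap S_i$.

\begin{claim}
We have $G\models\phi$ if and only if $H\models\phi$.
\end{claim}
\begin{proof}
We first show that for every $i\in[q]$ and $y\in V(G)$ there is $y'\in S_i$ with $y\equiv^q_{S_{i-1}}y'$ in $G$. This is trivial for $y\in S_{i-1}$. Otherwise, the selector provides $y'\in T_i$ with $y\equiv^q_{T_{i-1}}y'$ in $G_0$.

In $G$, Duplicator answers a move in $S_{i-1}$ with the same vertex, and answers all other moves by her strategy in $G_0$. That strategy maps vertices outside $T_{i-1}$ to vertices outside $T_{i-1}$. Such vertices have not been involved in any update, so they have the same colors and the same neighbors in $G$ as in $G_0$. Hence she wins in $G$.

Now suppose that $x_1,\dots,x_{i-1}$ take values in $S_{i-1}$. The vertices $y$ and $y'$ agree on membership in $D_i$ and on the rest of the formula, whose rank is less than $q$. So restricting $x_i$ to $S_i$ does not change the truth value. We apply this for $i=1,\dots,q$ in turn. What remains is the evaluation of $\phi$ in $H$.
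\end{proof}

The kernel is a subgraph of $G$, so it belongs to $\Cc$, and we need to evaluate the same sentence $\phi$ on it. We therefore maintain it in a new, smaller instance of $\mathbb D$, created at the start of the phase.

A vertex that joins $T_q$ has not been updated in this phase. We add it to $H$ and find its edges by scanning its adjacency list in $G_0$. A vertex is recolored in $H$ when it joins another set $T_i$, and the updates to $G$ are passed on to $H$. We have
\[
|T_q|+1\le(s+1)^q(|T_0|+1),
\]
and $G_0[T_q]$ has at most $s|T_q|$ edges. Hence the kernel receives at most $m'=\sigma\lceil m/b\rceil$ updates during the phase, for an integer $\sigma=\Oh(s^{q+1})$.

Let $\beta\ge2$ be an integer and put $b=2\sigma\beta$. Then $m'\le 2\sigma m/b=m/\beta$. Apart from the recursive instance, a phase takes time $\Oh(\tau m)$. So if $m\cdot f(m)$ denotes the total time of $\mathbb D(m)$, then
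\[
f(m)\le\Oh(b\tau)+2\sigma f(m').
\]
The depth of the recursion is at most $h=\lceil\log_\beta m\rceil$, and therefore
\[
f(m)=\Oh\big((2\sigma)^h\,b^q\,\tau\big).
\]

To handle arbitrarily many updates, we restart after every $sn$ of them and insert the current graph from scratch. Thus $m=\Oh(sn)$ suffices.

For a nowhere dense class, take $\beta=\lceil n^{\eps/(2q)}\rceil$. Then $h=\Oh(q/\eps)$ and $f(m)=\Oh\big(n^{\eps/2}(s\tau)^{\Oh(q^2/\eps)}\big)$. For small enough $\delta$ in Lemma~\ref{lem:selector} we get $s\cdot f(m)=\Oh(n^\eps)$, which covers the initialization as well. For a class of bounded expansion, $\sigma$ is a constant. Taking $\beta=\lceil2^{\sqrt{\log n}}\rceil$ gives $f(m)=2^{\Oh(\sqrt{\log n})}$.
\end{proof}

\subsection{Types over a small set}

We recall three static results. Given a linear order $\preceq$ on the vertices, let $\WR_r[v]$ be the set of vertices $u$ for which some path of length at most $r$ from $v$ to $u$ has $u$ as its smallest vertex. In particular $v\in\WR_r[v]$.

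\begin{theorem}\label{thm:static}
Let $\Cc$ be nowhere dense, fix a finite set of colors, and let $\delta>0$. The following hold for colored graphs $G\in\Cc$ with $\nu$ vertices.
\begin{enumerate}[label=(\alph*),nosep]
\item For every $r$, one can compute in time $\Oh(\nu^{1+\delta})$ an order for which all sets $\WR_r[v]$ have size $\Oh(\nu^\delta)$, together with these sets \cite[Section~6]{GKS}.
\item For every formula $\theta(x)$, the vertices satisfying $\theta$ can be listed in time $\Oh(\nu^{1+\delta})$ \cite{GKS,SSV}.
\item For every formula $\theta(\bar x,\bar y)$ there is a constant $e$ such that, for every set $Z$ of tuples, there are at most $(|Z|+1)^e$ distinct sets of the form $\{\bar b\in Z:G\models\theta(\bar a,\bar b)\}$ \cite{AA}.
\end{enumerate}
If $\Cc$ has bounded expansion, then (a) and (b) hold with $\delta=0$ \cite{Dvorak,DKT,KS}.
\end{theorem}

Item (c) is the bounded VC-dimension of definable set systems, combined with the Sauer--Shelah lemma. It concerns one fixed formula. The relation $\equiv^p_W$ refers to all of $W$ at once, so we need the following consequence.

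\begin{lemma}\label{lem:types}
For every $p$ there is a constant $e$ with the following property. For every colored graph $G\in\Cc$ with $\nu$ vertices and every $W\subseteq V(G)$, the relation $\equiv^p_W$ has $\Oh((|W|+1)^e)$ classes of vertices. For every $\delta>0$ they can be computed in time $\Oh(\nu^{1+\delta})$ per class, and in time $\Oh(\nu)$ per class if $\Cc$ has bounded expansion.
\end{lemma}
\begin{proof}
Add $W$ as a color. The relation $\equiv^j_W$ on $k$-tuples is defined by a formula $\eta_{j,k}(\bar y,\bar y')$ that does not depend on $W$. The formula $\eta_{0,k}$ says that the tuples have the same atomic type and, coordinate by coordinate, the same equalities and adjacencies with every vertex of $W$. Then
\[
\eta_{j+1,k}(\bar y,\bar y')=\forall z\,\exists z'\,\eta_{j,k+1}(\bar yz,\bar y'z')\ \wedge\ \forall z'\,\exists z\,\eta_{j,k+1}(\bar yz,\bar y'z').
\]

We show by induction on $j$ that, for every $k$, the number of classes is polynomial in $|W|$. For $j=0$, apply Theorem~\ref{thm:static}(c) to the adjacency relation with $Z=W$. For the step, let $Z$ contain one $(k+1)$-tuple from each class of $\equiv^j_W$. The class of $\bar y$ under $\equiv^{j+1}_W$ is determined by the set
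\[
\{\bar b\in Z:\ G\models\exists z\,\eta_{j,k+1}(\bar yz,\bar b)\}.
\]
By Theorem~\ref{thm:static}(c), the number of these sets is polynomial in $|Z|$.

To compute the classes, pick an unclassified vertex, mark it with a new color, and list its class by Theorem~\ref{thm:static}(b). Repeat until all vertices are classified.
\end{proof}

We also use the following form of Gaifman's locality theorem~\cite{Gaifman}; a closely related statement appears in~\cite{PST}. It is essential that $p$ and $r$ do not depend on $|W|$ or $|T|$, so we give a proof in Appendix~\ref{sec:app}.

\begin{lemma}[Locality]\label{lem:local}
For every $q$ there are $p,r\ge1$ with the following property. Let $G$ be a colored graph, let $W,T,C\subseteq V(G)$, and let $y,y'\notin W$. Suppose that the balls of radius $r$ around $y$ and $y'$ in $G-W$ are contained in $C$ and disjoint from $T$. If $y\equiv^p_W y'$ in $G[C\cup W]$, then $y\equiv^q_T y'$ in $G$.
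\end{lemma}

\subsection{Constructing the selector}

We now prove Lemma~\ref{lem:selector}. Take $p$ and $r$ from Lemma~\ref{lem:local}. Compute the order of Theorem~\ref{thm:static}(a) for $G_0$ and radius $2r$, and let $w$ bound the sizes of the sets $\WR_{2r}[v]$. Every vertex has at most $w$ smaller neighbors, which gives the bound on the number of edges. For a vertex $u$, define
\[
W_u=\WR_{2r}[u],\qquad X_u=\{y:u\in\WR_r[y]\},\qquad C_u=\{z:u\in\WR_{2r}[z]\}.
\]
Add a symbol $\bot$, smaller than all vertices, with $W_\bot=\emptyset$ and $X_\bot=C_\bot=V(G_0)$. Concatenating two paths shows that
\begin{equation}\label{eq:wr}
u,u'\in\WR_r[y]\ \text{ and }\ u'\preceq u\qquad\Longrightarrow\qquad u'\in W_u .
\end{equation}

\subparagraph*{Initialization}
For every $u$, including $\bot$, we partition $X_u$ into the classes of $\equiv^p_{W_u}$ in $G_0[C_u\cup W_u]$. We call them \emph{$u$-classes}. By Lemma~\ref{lem:types}, for each $u$ there are at most $\lambda=\Oh((w+1)^e)$ of them.

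The graphs $G_0[C_u\cup W_u]$ have at most $(2w+1)\nu$ vertices in total. They can be constructed by scanning the smaller neighbors of their vertices. The sets $X_u$ are found by breadth-first search from $u$ among the vertices of $C_u$. So this step takes time $w^{\Oh(1)}\cdot\Oh(n^\delta\nu\log n)$.

\subparagraph*{Owners}
Let $\overline T=\bigcup_{a\in T}\WR_r[a]$, so $T\subseteq\overline T$ and $|\overline T|\le w|T|$. For $y\notin\overline T$, let $\own(y)$ be the largest element of $\WR_r[y]\cap\overline T$, or $\bot$ if this set is empty.

\begin{lemma}\label{lem:owner}
Let $y,y'\notin\overline T$ have the same owner $u$ and lie in the same $u$-class. Then $y\equiv^q_T y'$ in $G_0$.
\end{lemma}
\begin{proof}
We check the assumptions of Lemma~\ref{lem:local} with $W=W_u$ and $C=C_u$. We argue for $y$; the argument for $y'$ is the same. We have $y\notin W_u$, because $u\prec y$ and no element of $W_u$ is larger than $u$.

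Consider a path of length at most $r$ from $y$ to some $a\in T$. Its smallest vertex $u'$ belongs to both $\WR_r[y]$ and $\WR_r[a]\subseteq\overline T$. Hence $u\ne\bot$ and $u'\preceq u$, so $u'\in W_u$ by~\eqref{eq:wr}. Thus the ball around $y$ in $G_0-W_u$ is disjoint from $T$.

It remains to show that this ball lies in $C_u$, which is trivial for $u=\bot$. Otherwise, take a path of length at most $r$ from $y$ to a vertex $z$ in $G_0-W_u$. Prepend a path from $u$ to $y$ that witnesses $u\in\WR_r[y]$. If the resulting walk had a vertex smaller than $u$, then the first such vertex would belong to $W_u$ and would lie on the path from $y$ to $z$. This is impossible. So $u$ is the smallest vertex of the walk, and $z\in C_u$.
\end{proof}

\subparagraph*{Updates}
For every $u$ and every $u$-class, we keep a doubly linked list of those members of the class that lie outside $\overline T$ and have owner $u$. We make sure that $R$ contains $\overline T$ and the first element of every nonempty list. By Lemma~\ref{lem:owner}, this is all that a selector requires. Initially all vertices have owner $\bot$, and $|R|\le\lambda$.

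When a vertex $u$ joins $\overline T$, we add it to $R$ and remove it from its list. Then we scan $X_u$. Every $y\in X_u\setminus\overline T$ whose owner is smaller than $u$ is moved to the list of its $u$-class.

By~\eqref{eq:wr}, each list that changes belongs to $\bot$ or to a vertex of $W_u$. So at most $(w+1)\lambda$ lists change, however many vertices move. We add the first elements of those that are nonempty to $R$. Consequently,
\[
|R|\le\lambda+w|T|\,\big(1+(w+1)\lambda\big).
\]
Each vertex joins $\overline T$ at most once, so all scans together visit at most $w\nu$ vertices.

We have obtained a selector with $s=\Oh(w^{\Oh(1)})$ and $\tau=\Oh(w^{\Oh(1)}n^\delta\log n)$. The exponents of $w$ do not depend on $\delta$. For a nowhere dense class $w=\Oh(n^\delta)$, and it suffices to rescale $\delta$. For a class of bounded expansion $w=\Oh(1)$ and $\delta=0$. This proves Lemma~\ref{lem:selector}, and with it Theorem~\ref{thm:sparse}.

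\section{Lower bounds}\label{sec:lb}

We close with two consequences of known lower bounds. The first shows that the update time in Theorem~\ref{thm:ordered} cannot be doubly logarithmic.

\begin{proposition}\label{prop:lb}
There is an $\FO$ sentence that requires amortized update time $\Omega(\log n/\log\log n)$ on strings with non-crossing arcs, in the cell-probe model with cells of $\Oh(\log n)$ bits. This holds even if only the letters change.
\end{proposition}
\begin{proof}
In the marked ancestor problem, nodes of a fixed rooted tree are marked and unmarked, and a query asks whether a given node has a marked ancestor. Alstrup, Husfeldt and Rauhe~\cite{AHR} proved that this needs amortized time $\Omega(\log n/\log\log n)$ per operation in this model.

Write the tree as a string of parentheses and join matching parentheses by arcs. Store the marks as colors of the opening parentheses. To ask a query, temporarily give the opening parenthesis of the node a special color. The answer is positive if and only if there is an arc $xy$, with $x$ marked, and a special position $z$ such that $x\le z<y$.
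\end{proof}

The second concerns the promises. If data structures with our bounds can be constructed from $\phi$, then their initialization solves static model checking in fixed-parameter time. The static problem is $\mathsf{AW}[*]$-hard on every subgraph-closed class that is effectively somewhere dense~\cite{DKT,GKS}. It is also $\mathsf{AW}[*]$-hard on every hereditary class of ordered graphs of unbounded twin-width~\cite{TwIV}. This includes every subgraph-closed class with arbitrarily large grids, since such a class contains the matching of every permutation. So unless $\mathsf{FPT}=\mathsf{AW}[*]$, neither meta-theorem extends in this uniform sense to any of these classes.

\appendix
\section{Omitted proofs}\label{sec:app}

We write $H^r(y)$ for the subgraph of $H$ induced by the ball of radius $r$ around $y$.

\begin{lemma}\label{lem:gaifman}
For every $q$ there are $p_0$ and $r_0$ such that the following holds for every colored graph $H$, with any number of colors. If $(H^{r_0}(y),y)\equiv^{p_0}(H^{r_0}(y'),y')$, then $y\equiv^q y'$ in $H$.
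\end{lemma}
\begin{proof}
Let $\rho=2^q$ and $r_0=5\rho+2$. For a vertex set $X$, let $H_X$ be the subgraph induced by the vertices at distance at most $\rho$ from $X$, with this distance added as a color. Lemma~\ref{lem:layers}, with $\ell$ the distance from $X$, gives
\begin{equation}\label{eq:core}
z,z'\in X\ \text{ and }\ z\equiv^q z'\text{ in }H_X\qquad\Longrightarrow\qquad z\equiv^q z'\text{ in }H .
\end{equation}

Let $X$ be the set of vertices $z$ with $(H_{\{z\}},z)\equiv^q(H_{\{y\}},y)$. Distance at most $j$ is expressible with rank at most $j$. So $X$ is defined by a formula of rank at most $q+\rho$, whose truth at $z$ depends only on $H^\rho(z)$. In particular $y'\in X$, provided that $p_0\ge q+\rho$.

Call two vertices \emph{far} if their distance exceeds $2\rho+1$. If $z,z'\in X$ are far, then $H_{\{z,z'\}}$ is the disjoint union of the equivalent graphs $H_{\{z\}}$ and $H_{\{z'\}}$. Duplicator wins on it by swapping the two halves, so $z\equiv^q z'$ in $H$ by~\eqref{eq:core}. Hence we are done if $y$ and $y'$ are far, or if some $z\in X$ is far from both.

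Otherwise, all of $X$ lies within distance $4\rho+2$ of $y$, and also within this distance of $y'$. For a vertex $x$, let $X(x)$ be the set of elements of $X$ within distance $4\rho+2$ of $x$. Then $X(y)=X(y')=X$.

The condition $(H_{X(x)},x)\equiv^q(H_X,y)$ is expressed by a formula in $x$ whose rank is bounded by a function of $q$ alone. We take $p_0$ to be at least this bound. The truth of the formula depends only on $H^{r_0}(x)$. It holds at $y$, so it holds at $y'$. Thus $y\equiv^q y'$ in $H_X$, and~\eqref{eq:core} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Take $p_0$ and $r_0$ from Lemma~\ref{lem:gaifman}, and put $p=p_0+r_0$ and $r=r_0+1$. Let $H$ be $G-W$ with the following additional colors: the neighborhood of $a$, for each $a\in W\cup T$, and the singleton $\{a\}$, for each $a\in T\setminus W$.

The balls of radius $r$ around $y$ and $y'$ avoid $T$. So the colors coming from $T\setminus W$ do not occur in $H^{r_0}(y)$ or $H^{r_0}(y')$. Both of these graphs lie in $C$.

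Consider Duplicator's strategy for $y\equiv^p_W y'$ in $G[C\cup W]$. It preserves the colors coming from $W$. During the first $p_0$ rounds it answers a move in one of the two balls of radius $r_0$ with a move in the other. Otherwise, Spoiler would win in $r_0$ further rounds by pebbling a short path that avoids $W$. Hence $(H^{r_0}(y),y)\equiv^{p_0}(H^{r_0}(y'),y')$, and Lemma~\ref{lem:gaifman} gives $y\equiv^q y'$ in $H$.

Extend this strategy to $G$ by answering every move in $W$ with the same vertex. The additional colors ensure that it respects equality and adjacency with every vertex of $W\cup T$. Therefore $y\equiv^q_T y'$ in $G$.
\end{proof}

\end{document}
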